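# Equilibrium heat diffusion in anharmonic crystals with velocity flips

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an anharmonic Hamiltonian lattice in which each particle reverses its velocity at rate $\gamma>0$. We prove that the equilibrium fluctuations of the conserved quantities converge, under diffusive scaling, to the linear stochastic heat equation with Green–Kubo coefficients, and that the conductivity is strictly positive. The result holds for every temperature and flip rate. It covers convex pinned crystals in all dimensions, unpinned chains and rotor chains, for potentials with bounded second derivatives. The proof resembles X.-M. Li's homogenization of randomly perturbed geodesics, and handles infinitely many particles by means of a position operator for observables.

## 1. The problem and previous results

Deriving the heat equation from an anharmonic Hamiltonian lattice is a basic problem of statistical mechanics. The velocity-flip model adds a very degenerate noise. It moves neither positions nor energy, so all transport comes from the Hamiltonian forces. The best previous results are the following.

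* **Anharmonic models with flips.** Fritz, Funaki and Lebowitz [FFL] classified the regular translation-invariant stationary states. Bernardin and Olla [BO] proved that the Green–Kubo conductivity exists, and bounded it for unpinned chains. See also [B, BHLLO]. These results do not give a space-time scaling limit.
* **Harmonic models.** Here the second moments satisfy closed equations. The heat equation is known for flips [KOS1, KOS2] and for a chaotic deterministic forcing [CLO].
* **Anharmonic models with a stronger noise.** Olla and Sasada [OS] proved the equilibrium fluctuation limit for a one-dimensional unpinned chain. Their noise acts on positions as well as momenta, and itself transports energy. Their potential is even and convex, with $\inf V''/\sup V''>(3/4)^{1/16}$. This remains the anharmonic result cited in the September 2026 account [KOS2].

The proof in [OS] uses Varadhan's non-gradient method, which needs a spectral gap and a sector condition for the noise. As Olla explains in [O], this excludes noises acting only on velocities. Even for a disordered harmonic chain, [ES] adds a second noise to the flips.

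**What is new.** We prove the equilibrium fluctuation limit for anharmonic systems with velocity flips alone. There is no weak-coupling or small-anharmonicity assumption.

**Relation to Li's work.** In [Li], a point moves at bounded speed while noise acts only on the direction of its velocity. Parallel transport commutes with the noise and reduces the fast motion to one fixed process. The velocity has mean zero for that process, so a corrector in the style of [PSV] gives the diffusion limit.

The many-body problem has a similar structure. The moving point is an *observable*. Its position in direction $\xi$ is the self-adjoint operator

$$Q=\theta^{-1}\log\Big(\sum_x e^{\theta\xi\cdot x}\,\nabla_x^*\nabla_x\Big).$$

This operator commutes with the noise, and its velocity is bounded and odd in the momenta. The unitaries $e^{ihQ}$ act as parallel transport between wave numbers. This is Proposition 4, the main new step.

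## 2. Models and theorem

All potentials are smooth, with derivatives of at most polynomial growth. We consider three models.

* **(P) Pinned crystal.** Here $d\ge1$, $\omega_x=(q_x,p_x)\in\mathbb R^2$ for $x\in\mathbb Z^d$, and $0<c\le V'',W''\le C$.
* **(U) Unpinned chain.** Here $d=1$ and $\omega_x=(r_x,p_x)\in\mathbb R^2$. We assume $|V''|\le C$, $V''\ge c>0$ outside a compact set, and that $V''$ and $V'''$ have no common zero.
* **(R) Rotor chain.** Here $d=1$ and $\omega_x=(r_x,p_x)\in(\mathbb R/2\pi\mathbb Z)\times\mathbb R$. We assume that $V''$ and $V'''$ have no common zero, as for $V=1-\cos r$.

In (U) and (R), put $W=0$, read $q_{x+1}-q_x$ as $r_x$, and put $\partial_{q_x}=\partial_{r_{x-1}}-\partial_{r_x}$. The energies and forces are

$$e_x=\tfrac12p_x^2+W(q_x)+\sum_{i=1}^dV(q_{x+\mathbf e_i}-q_x),\qquad F_x=-\partial_{q_x}\sum_ye_y .$$

Let $\sigma_x$ reverse $p_x$, and let $D_x=\sigma_x-1$. The generator is

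$$L=A+\gamma S,\qquad A=\sum_xA_x,\quad A_x=p_x\partial_{q_x}+F_x\partial_{p_x},\quad S=\sum_xD_x .$$

The process starts from the Gibbs measure $\mu\propto e^{-\Phi}$, where $\Phi=\sum_xe_x/T$. In (P), $\mu$ is the limit of the periodic finite-volume Gibbs measures. In the other models it is a product measure. A nonzero tension in (U) is included by adding a linear term to $V$, which does not change the dynamics.

Let $P_t$ be the semigroup and $\tau_x$ the translations, with $\tau_xe_0=e_x$. Write $\langle f,g\rangle=\mu(\bar fg)-\mu(\bar f)\mu(g)$.

Put $\eta^1=e_0-\mu(e_0)$. In (U) there is a second conserved density, $\eta^2=r_0-\mu(r_0)$. Let $\nu\in\{1,2\}$ be the number of these densities. They satisfy

$$L\eta^\alpha=\sum_i(\tau_{-\mathbf e_i}-1)j_i^\alpha,\qquad j^1_i=-p_{\mathbf e_i}V'(q_{\mathbf e_i}-q_0),\quad j^2=-p_1.\tag{1}$$

For $\xi\in\mathbb R^d$, define the $\nu\times\nu$ matrices $\chi^{\alpha\beta}=\sum_x\langle\eta^\alpha,\tau_x\eta^\beta\rangle$ and

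$$\Sigma^{\alpha\beta}(\xi)=\lim_{\lambda\downarrow0}\int_0^\infty e^{-\lambda t}\sum_x\langle\xi\cdot j^\alpha,\tau_xP_t(\xi\cdot j^\beta)\rangle\,dt,\qquad K(\xi)=\chi^{-1}\Sigma(\xi).$$

The conductivity is the symmetric matrix $\kappa$ with $\Sigma^{11}(\xi)=T^2\,\xi\cdot\kappa\xi$. For $\varphi\in\mathcal S(\mathbb R^d;\mathbb R^\nu)$, the fluctuation field is

$$Y_t^\varepsilon(\varphi)=\varepsilon^{d/2}\sum_x\varphi(\varepsilon x)\cdot(\tau_x\eta)\big(\omega(t/\varepsilon^2)\big).$$

**Theorem.** *In each model, the following hold for all $T>0$ and $\gamma>0$.*

**(a)** *The matrix $\Sigma(\xi)$ exists and is positive definite for $\xi\neq0$. With constants independent of $\gamma$,*
$$\frac{c\gamma}{1+\gamma^2}\le\kappa\le\frac C\gamma .$$
*In (U), $\Sigma(\xi)=\xi^2\operatorname{diag}\big(T^2\kappa,\;T/(2\gamma)\big)$.*

**(b)** *For every $\xi$, locally uniformly in $t\ge0$,*
$$\lim_{\varepsilon\to0}\sum_xe^{i\varepsilon\xi\cdot x}\langle\eta^\alpha,\tau_xP_{t/\varepsilon^2}\eta^\beta\rangle=\big(\chi e^{-tK(\xi)}\big)^{\alpha\beta}.$$

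**(c)** *For every $t_0$, $Y^\varepsilon$ converges in law in $C([0,t_0];\mathcal S')$ to the stationary centred Gaussian process with*
$$\mathbb E\,Y_0(\varphi)Y_t(\psi)=\int\overline{\hat\varphi(\xi)}\cdot\chi e^{-tK(\xi)}\hat\psi(\xi)\,\frac{d\xi}{(2\pi)^d}.$$

In (P) and (R), let $c_v=\chi/T^2$ be the specific heat. The limit is then the stationary solution of

$$\partial_tY=c_v^{-1}\nabla\cdot\kappa\nabla Y+\nabla\cdot\big(\sqrt{2T^2\kappa}\;\dot{\mathcal W}\big),$$

where $\dot{\mathcal W}$ is space-time white noise.

The main new statements are (b) and (c). The existence argument in (a) is that of [BO]. We do not treat the nonlinear hydrodynamic limit, boundary-driven steady states, or quartic potentials.

## 3. Observables at a fixed wave number

Let $\mathcal C$ be the smooth local functions all of whose derivatives grow at most polynomially. Let $\mathcal C_b\subset\mathcal C$ consist of the bounded functions with bounded derivatives. Let $\mathcal H$ be complex $L^2(\mu)$ modulo constants, with $\|f\|^2=\langle f,f\rangle$. Write $\nabla_x$ for the gradient in $\omega_x$, and $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$.

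The measure $\mu$ has all moments. We use the standard covariance estimate

$$|\langle f,g\rangle|\le C\sum_{x,y}e^{-c|x-y|}\|\nabla_xf\|_{L^2}\|\nabla_yg\|_{L^2}.\tag{2}$$

It also holds, uniformly, for the finite-volume conditional measures. In (P) it is the Helffer–Sjöstrand estimate [HS] for a uniformly convex potential with bounded, finite-range Hessian. In (U) and (R) it follows from independence and the one-site Poincaré inequality.

Define

$$|||f|||=\sup\Big\{\Big\|\sum_xc_x\tau_xf\Big\|:\ c\text{ finitely supported},\ \sum_x|c_x|^2\le1\Big\}.$$

The elements of $\mathcal H$ with finite norm form a Banach space. Let $\mathcal A$ be the closure of $\mathcal C$ in it. For $f\in\mathcal C$, (2) gives

$$|||f|||\le C\sum_x\|\nabla_xf\|_{L^2}.\tag{3}$$

By cutoff, $\mathcal C_b$ is dense in $\mathcal A$. We also have

$$|||f|||\le Cn^d\|f\|\quad\text{if }f\in\mathcal C\text{ depends only on }\Lambda_n.\tag{4}$$

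To prove (4), let $g$ be the conditional expectation of $f$ given the sites outside $\Lambda_n$. The function $f-g$ is orthogonal to all but $O(n^d)$ of its translates, so it satisfies the bound. The function $g$ depends only on boundary sites. Its derivatives are conditional covariances of $f$ with $-\nabla_y\Phi$, which has bounded conditional variance by (2). Now apply (3) to $g$.

For $k\in\mathbb R^d$ and $f,g\in\mathcal C$, put $\langle f,g\rangle_k=\sum_xe^{ik\cdot x}\langle f,\tau_xg\rangle$. With $\hat c(k)=\sum_xc_xe^{-ik\cdot x}$,

$$\Big\langle\sum_xc_x\tau_xf,\sum_xc'_x\tau_xg\Big\rangle=\int_{[-\pi,\pi]^d}\overline{\hat c(k)}\,\hat c'(k)\,\langle f,g\rangle_k\,\frac{dk}{(2\pi)^d}.\tag{5}$$

Thus these forms are nonnegative and $|||f|||=\sup_k\|f\|_k$. They extend to $\mathcal A$, where they remain continuous in $k$ and satisfy (5).

Let $\mathcal H_k$ be the Hilbert space obtained from $(\mathcal A,\|\cdot\|_k)$ by quotient and completion. In it, $\tau_yf=e^{-ik\cdot y}f$. The space $\mathcal H_0$ is the usual space of extensive observables [S].

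**Lemma 1.** *Let $G$ be bounded on $\mathcal H$, with $G\mathcal C_b\subset\mathcal A$ and $G\tau_x=e^{ik'\cdot x}\tau_xG$. Then $G$ acts on $\mathcal A$, and from $\mathcal H_k$ to $\mathcal H_{k+k'}$ for every $k$, with norm at most $\|G\|$.*

*Proof.* The bound $|||Gf|||\le\|G\|\,|||f|||$ is immediate, so $G\mathcal A\subset\mathcal A$. By (5),
$$\int|\hat c(k)|^2\|Gf\|_{k+k'}^2\,dk\le\|G\|^2\int|\hat c(k)|^2\|f\|_k^2\,dk.$$
Take translated Fejér kernels for $|\hat c|^2$ and use continuity in $k$. ∎

For a positive weight $a$, put $\mathcal E_a(f)=\sum_xa_x\|\nabla_xf\|_{L^2}^2$. This is the form of the symmetric operator $\sum_xa_x\nabla_x^*\nabla_x$ on $\mathcal C$, so it is closable. We keep the same notation for its closure.

In (P), let $\Phi_n$ consist of the terms of $\Phi$ involving only sites of $\Lambda_n$. Its Hessian $H$ is uniformly positive, bounded and nearest-neighbour. Conjugation by $e^{-m|x|}$ changes it by $O(m)$. We can therefore fix $m\in(0,1]$ so that, for all $n$, all configurations and all real $v$,

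$$\sum_{x,y}e^{-2m|x|}\,v_x\cdot H_{xy}v_y\ge0.\tag{6}$$

In (U) and (R), take $m=1$.

Put $b_x=e^{m|x|}$, and let $\mathcal Y$ be the form domain of $\mathcal E_b$. By (3), the Hilbert space $\mathcal Y$ embeds continuously in $\mathcal A$. A sequence that is bounded in $\mathcal Y$ and converges in $\mathcal H$ converges weakly in $\mathcal Y$, so its limit lies in $\mathcal A$.

## 4. The dynamics

Given the Poisson clocks $N_x$, substitute $p_x=(-1)^{N_x(t)}\tilde p_x$. The equations of motion become a uniformly Lipschitz ODE in $\ell^2(e^{-|x|})$, which constructs the process.

By Gronwall's lemma, the process is the limit of those generated by $L^n=\sum_{x\in\Lambda_n}(A_x+\gamma D_x)$. Their semigroups $P_t^n$ preserve $\mathcal C$ and $\mu$. Their adjoints are $\Theta P_t^n\Theta$, where $\Theta$ reverses all momenta. Hence $P^n_t\to P_t$ strongly in $\mathcal H$, and

$$P_t^*=\Theta P_t\Theta,\qquad P_tf-f=\int_0^tP_sLf\,ds\quad(f\in\mathcal C).\tag{7}$$

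**Lemma 2.** *Let $\gamma\ge0$.*

*(i) There is $c_1$ such that, whenever $\log a$ is 1-Lipschitz, $P_t$ preserves the domain of $\mathcal E_a$ and $\mathcal E_a(P_tf)\le e^{2c_1t}\mathcal E_a(f)$.*

*(ii) $P_t$ is a strongly continuous contraction semigroup on $\mathcal A$, on $\mathcal H$ and on every $\mathcal H_k$. In each space, $\mathcal C$ is a core.*

*Proof.* (i) The linearized equations have bounded nearest-neighbour coefficients, and flips are isometries. So the Jacobian of the random flow has norm at most $e^{c_1t}$ on $\ell^2(a^{-1})$. Duality and invariance of $\mu$ give the estimate for $P_t^n$ on $\mathcal C$. Lower semicontinuity and density give it for $P_t$.

(ii) By (i), $P_t\mathcal C\subset\mathcal Y$, so Lemma 1 applies. By (7), $|||P_tf-f|||\le t\,|||Lf|||$. Thus the semigroup is strongly continuous and its generator extends $L|_{\mathcal C}$.

Fix $f\in\mathcal C$ and $\lambda>c_1$. The functions $u=\int_0^te^{-\lambda s}P^n_sf\,ds\in\mathcal C$ are bounded in $\mathcal Y$, uniformly in $n$ and $t$. For large $n$,

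$$(\lambda-L)u=f-e^{-\lambda t}P_t^nf-\sum_{x\notin\Lambda_n}p_x\partial_{q_x}u .$$

The last term depends only on $\Lambda_{n+1}$ and is $O(e^{-mn/2})$ in $L^2$. By (4), the right side tends to $f$ in $\mathcal A$ as $n,t\to\infty$. So $(\lambda-L)\mathcal C$ is dense in all the spaces concerned. ∎

Let $L_k$ be the generator on $\mathcal H_k$. Let $\Pi_l$ project onto the span of the functions that are odd in exactly $l$ momenta and even in the others. These are mutually orthogonal projections on each $\mathcal H_k$, and $\Theta=\sum_l(-1)^l\Pi_l$.

From now on, "even" and "odd" without qualification refer to $\Theta$, and $f^e,f^o$ are the corresponding parts of $f$. The Dirichlet form of the noise is

$$\mathcal D_k(f)=2\gamma\sum_l l\,\|\Pi_lf\|_k^2\ \ge\ 2\gamma\|f^o\|_k^2.\tag{8}$$

We write $\mathcal D$ for the analogous form on $\mathcal H$. Since $A$ is antisymmetric on the core $\mathcal C$, equations (5) and (7) give, for $f,g\in\operatorname{Dom}L_k$,

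$$L_k^*=\Theta L_k\Theta,\qquad\langle L_kf,g\rangle_k+\langle f,L_kg\rangle_k=-2\mathcal D_k(f,g).\tag{9}$$

## 5. The position operator

Fix $\xi\in\mathbb R^d$ and $\theta>0$ with $\theta|\xi|\le m/2$. Put $a_x=e^{\theta\xi\cdot x}$, and let $M$ be the nonnegative self-adjoint operator of $\mathcal E_a$ on $\mathcal H$. It commutes with every flip, hence with every $\Pi_l$. Moreover,

$$M\tau_y=e^{\theta\xi\cdot y}\tau_yM.\tag{10}$$

**Lemma 3.** *The operator $M$ is injective, and $M\mathcal C$ is dense in $\mathcal A$. The group $(M^{ih})_{h\in\mathbb R}$ acts on $\mathcal A$ as a strongly continuous group of isometries.*

*Proof.* Fix $f\in\mathcal C_b$. We first show that

$$\sup_{s\ge0}\mathcal E_b(e^{-sM}f)<\infty.\tag{11}$$

In (U) and (R), $e^{-sM}f$ lies in $\mathcal C$ and depends on the same sites as $f$. On those sites $a$ and $b$ are comparable, and $\mathcal E_a(e^{-sM}f)$ decreases in $s$. This gives (11).

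In (P), let $u_n(s)=\mathbb Ef(X(s))$, viewed as a function of the initial point of the diffusion

$$dX_x=-a_x\nabla_x\Phi_n\,ds+\sqrt{2a_x}\,d\beta_x,\qquad x\in\Lambda_n.$$

Here the $\beta_x$ are independent planar Brownian motions. Call the generator $-M^n$. The first variation solves $\dot v_x=-a_x\sum_yH_{xy}v_y$. By (6), $\sum_xe^{-2m|x|}a_x^{-1}|v_x|^2$ is nonincreasing. Therefore $|\nabla_xu_n(s)|\le C_fe^{-m|x|}a_x^{-1/2}$, and so

$$(1+a_x)\,|\nabla_xu_n(s)|\le C_fe^{-3m|x|/4}$$

uniformly in $n$ and $s$. In particular, the functions $u_n(s)\in\mathcal C$ are bounded in $\mathcal Y$.

Only boundary sites contribute to

$$(M-M^n)u_n=\sum_{x\in\Lambda_n}a_x\nabla_x(\Phi-\Phi_n)\cdot\nabla_xu_n.$$

This error is therefore exponentially small in $n$ in $\mathcal H$, uniformly in $s$. By (4), the same holds in $\mathcal A$. Duhamel's formula gives $u_n(s)\to e^{-sM}f$ in $\mathcal H$, hence weakly in $\mathcal Y$. This proves (11).

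In all three models, $a\le b$ and $\sqrt{a_xb_x}\ge e^{m|x|/4}$. So (3) and Cauchy–Schwarz give

$$|||u|||\le C\,\mathcal E_a(u)^{1/4}\mathcal E_b(u)^{1/4}\qquad(u\in\mathcal Y).$$

The spectral theorem gives $\mathcal E_a(e^{-sM}f)\le\|f\|^2/s$ and $\mathcal E_a(e^{-sM}f-e^{-s'M}f)\le|s-s'|\,\|Mf\|^2$. With (11), we obtain

$$|||e^{-sM}f|||\le C_fs^{-1/4},\qquad|||e^{-sM}f-e^{-s'M}f|||\le C_f|s-s'|^{1/4}.\tag{12}$$

The first bound shows that $M$ is injective.

Next, $f-e^{-sM}f$ lies in the closure of $M\mathcal C$ in $\mathcal A$. In the product cases this is immediate. In (P), it follows from $f-u_n(s)=\int_0^sM^nu_n$, the error bound and weak convergence. Letting $s\to\infty$ proves that $M\mathcal C$ is dense.

Finally, for $h\ne0$, the spectral theorem gives

$$M^{ih}f-f=\frac1{\Gamma(-ih)}\int_0^\infty(e^{-sM}f-e^{-s}f)\,s^{-1-ih}\,ds.$$

By (12), the integral converges absolutely in $\mathcal A$, and the right side is $O(h)$ there as $h\to0$. Equation (10), Lemma 1 and density finish the proof. ∎

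Define $Q=\theta^{-1}\log M$ and $J_h=e^{ihQ}$. By (10), $Q\tau_y=\tau_y(Q+\xi\cdot y)$. Lemmas 1 and 3 show that

$$J_h:\mathcal H_0\to\mathcal H_{h\xi}$$

is unitary and intertwines the projections $\Pi_l$. It therefore preserves parity and the Dirichlet form.

**Proposition 4 (bounded odd velocity).** *For small $h\neq0$, with equality of domains,*
$$L(h):=J_h^{-1}L_{h\xi}J_h=L_0+hB_h.$$
*The operators $B_h$ are bounded and anticommute with $\Theta$. They converge in operator norm to an operator $B$ as $h\to0$.*

*Proof.* Let $U_t$ be the unitary group on $\mathcal H$ of the dynamics with $\gamma=0$. It satisfies $U_{-t}=\Theta U_t\Theta$. Lemma 2(i) gives

$$\|M^{1/2}U_tf\|\le e^{c_1|t|}\|M^{1/2}f\|\qquad(t\in\mathbb R).$$

Let $f,g$ have compact spectral support in $(0,\infty)$ for $M$. The entire function $z\mapsto\langle M^{i\bar z}g,U_tM^{iz}f\rangle$ is bounded on horizontal strips. On the lines $\operatorname{Im}z=\pm\frac12$, its modulus is at most $e^{c_1|t|}\|f\|\|g\|$. For the lower line, use the estimate for $U_{-t}$.

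By the three-lines theorem, $U_t(z)=M^{-iz}U_tM^{iz}$ defines a holomorphic family of bounded operators with

$$\|U_t(z)\|\le e^{c_1|t|}\qquad\big(|\operatorname{Im}z|<\tfrac12\big).$$

For a unit vector $f$, the function $\langle f,(U_t^{-1}U_t(z)-1)f\rangle$ vanishes at $z=0$. Its real part is at most $e^{c_1|t|}-1$. By the Borel–Carathéodory inequality, its modulus is at most $C|t||z|$ for $|z|\le\frac14$ and $|t|\le1$. The norm of an operator is at most twice its numerical radius. Hence

$$\frac{U_t(z)-U_t}{tz}$$

is holomorphic and bounded on $|z|<\frac14$, uniformly in $0<|t|\le1$. By Cauchy's estimate, it is uniformly Lipschitz on $|z|\le\frac18$.

For small real $h\ne0$, put $B_h^t=(J_h^{-1}U_tJ_h-U_t)/(th)$. These operators commute with translations and preserve $\mathcal A$. By Lemma 1, the bounds

$$\|B^t_h\|\le C,\qquad\|B_h^t-B_{h'}^t\|\le C|h-h'|$$

hold on $\mathcal H_0$.

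Let $\mathsf A_k$ be the generator of $U_t$ on $\mathcal H_k$. A vector is in the domain of the generator of a unitary group exactly when its displacement is $O(t)$. So $J_h^{-1}\mathsf A_{h\xi}J_h$ and $\mathsf A_0$ have the same domain. Letting $t\to0$ gives

$$J_h^{-1}\mathsf A_{h\xi}J_h=\mathsf A_0+hB_h,$$

where $B_h$ satisfies the same two bounds. Both generators anticommute with $\Theta$, so $B_h$ does too.

To restore the noise, put $\mathsf S_k=-2\sum_l l\,\Pi_l$ on $\mathcal H_k$. The operator $\mathsf A_k+\gamma\mathsf S_k$, on the intersection of the two domains, is dissipative and extends $L|_{\mathcal C}$. By Lemma 2(ii) and maximal dissipativity, its closure is $L_k$. Since $J_h$ intertwines $\mathsf S_0$ and $\mathsf S_{h\xi}$, taking closures proves the claim. ∎

## 6. The conserved quantities

This section uses commutators in the spirit of [FFL]. Put $R_{xy}=p_x\partial_{p_y}-p_y\partial_{p_x}$.

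**Lemma 5.** *If $y=x+\mathbf e_i$ and $f\in\mathcal C$, then $(p_x^2+p_y^2)R_{xy}f\in A_x\mathcal C+A_y\mathcal C$.*

*Proof.* Write $R=R_{xy}$, and evaluate the derivatives of $V$ at $q_y-q_x$. Direct computation gives $X:=[A_x,A_y]=V''R$, and

$$\begin{aligned}p_y[A_y,X]&=p_y^2V'''R+F_yX-V''p_xA_y,\\ p_x[A_x,X]&=-p_x^2V'''R+F_xX+V''p_yA_x.\end{aligned}$$

Subtract these identities and use $(V'')^2+(V''')^2\ge c$. We find that $Z=(p_x^2+p_y^2)R$ is a finite sum $\sum_lg_lZ_l$, with real $g_l\in\mathcal C$ and

$$Z_l\in\{A_x,\ A_y,\ X,\ [A_x,X],\ [A_y,X]\}.$$

The fields $Z$ and $Z_l$ are antisymmetric in $L^2(\mu)$. Taking adjoints gives $Zf=\sum_lZ_l(g_lf)$, which lies in $A_x\mathcal C+A_y\mathcal C$. ∎

**Proposition 6.** *The densities $\eta^\alpha$ form a basis of $\ker L_0$.*

*Proof.* They belong to the kernel by (1). We have $\langle\eta^1,p_0^2\rangle_0=T^2$. In (U) we also have $\langle\eta^2,p_0^2\rangle_0=0$ and $\langle\eta^2,V'(r_0)\rangle_0=T$. So they are linearly independent, and $\chi>0$.

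Let $u\in\ker L_0$, and put $\ell(f)=\langle u,f\rangle_0$. After subtracting a combination of the $\eta^\alpha$, we may assume $\ell(p_0^2)=0$. In (U) we may also assume $\ell(V'(r_0))=0$. We show that $\ell=0$.

*Rotations.* By (9), $u=\Pi_0u$ and $L_0^*u=0$. Thus $\ell$ is invariant under every flip and vanishes on $A\mathcal C$. Since $2A_x=A-\sigma_xA\sigma_x$, it vanishes on each $A_x\mathcal C$.

Apply Lemma 5 to $f/(\delta+p_x^2+p_y^2)$ and let $\delta\to0$, using (4). This gives $\ell(R_{xy}f)=0$ for neighbours $x,y$. The identity $[R_{xy},R_{yz}]=R_{xz}$ extends it to all pairs.

*Factorization.* Let $\psi\in\mathcal C$ be a centred function of $p_0$ or, in (U) and (R), of $r_0$. We claim that for $g\in\mathcal C$,

$$\ell(g\,\tau_y\psi)\to\mu(g)\ell(\psi)\qquad(|y|\to\infty).\tag{13}$$

It suffices to treat centred $g$. The variable in $\tau_y\psi$ is independent of all the others. So for large $y$, the function $g\,\tau_y\psi$ is orthogonal to its nontrivial translates, and its $\mathcal H_0$ norm is $\|g\|\|\psi\|$. Its $\mathcal H_0$ inner product with a fixed local function has a bounded number of nonzero terms. Each tends to zero by (2). Hence $g\,\tau_y\psi\to0$ weakly, which proves (13).

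*Momenta.* For distant $y$,

$$R_{xy}(p_yf)=T\partial_{p_x}^*f-(p_y^2-T)\,\partial_{p_x}f.$$

By (13), $\ell(\partial_{p_x}^*f)=0$ for all $f\in\mathcal C$.

*Positions.* We have $A_x=T(\partial_{p_x}^*\partial_{q_x}-\partial_{q_x}^*\partial_{p_x})$ and $\partial_{p_x}\mathcal C=\mathcal C$. Hence $\ell(\partial_{q_x}^*f)=0$.

In (U) and (R), this says that $\ell(\partial_{r_x}^*f)$ does not depend on $x$. By (13), its value is $T^{-1}\mu(f)\ell(V'(r_0))$. In (U), this is zero by our normalization. In (R), the function $f=e^{V(r_0)/T}$ satisfies $\partial_{r_0}^*f=0$, which forces $\ell(V'(r_0))=0$.

In every model, therefore, $\ell$ vanishes on $M\mathcal C$. This space is dense by Lemma 3. ∎

## 7. The corrector and the proof of (a)

In this section, norms and inner products are those of $\mathcal H_0$. Let $\mathcal V$ be the Hilbert space obtained by completion in the seminorm $\mathcal D_0^{1/2}$. By (8), the map $w\mapsto w^o$ is continuous from $\mathcal V$ to $\mathcal H_0$.

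The next lemma gives the resolvent conditions of [KV]. Its proof is the parity argument of [BO].

**Lemma 7.** *Let $j\in\mathcal H_0$ be odd, and let $w_\lambda=(\lambda-L_0)^{-1}j$. As $\lambda\downarrow0$, we have $\lambda\|w_\lambda\|^2\to0$, and $w_\lambda$ converges in $\mathcal V$ to a limit $w[j]$. For odd $j,j'$,*
$$\langle j,w[j']^o\rangle=\mathcal D_0(w[j],w[j']).$$

*Proof.* By (8) and (9),

$$\lambda\|w_\lambda\|^2+\mathcal D_0(w_\lambda)=\operatorname{Re}\langle w_\lambda^o,j\rangle\le\frac{\|j\|^2}{2\gamma}.\tag{14}$$

The first identity in (9) gives $\langle L_0f,\Theta g\rangle=\langle\Theta f,L_0g\rangle$. Combining it with the second gives

$$\langle L_0f,g^e\rangle+\langle f^o,L_0g\rangle=-\mathcal D_0(f,g).$$

With $f=w_\lambda$ and $g=w_{\lambda'}$, this reads

$$\lambda\langle w_\lambda,w^e_{\lambda'}\rangle+\lambda'\langle w^o_\lambda,w^o_{\lambda'}\rangle+\mathcal D_0(w_\lambda,w_{\lambda'})=\langle w_\lambda^o,j\rangle.$$

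Let $w,w'$ be weak limit points in $\mathcal V$. Send first $\lambda$ and then $\lambda'$ to zero along the corresponding sequences. We get $\mathcal D_0(w,w')=\langle w^o,j\rangle$.

This holds for every ordered pair of limit points, so $\mathcal D_0(w-w')=0$. The left side of (14) then tends to $\mathcal D_0(w)$. This forces strong convergence in $\mathcal V$ and $\lambda\|w_\lambda\|^2\to0$. Polarization gives the last assertion. ∎

**Proof of (a).** By Lemma 7, $\Sigma(\xi)$ exists and is the Gram matrix of the vectors $w[\xi\cdot j^\alpha]$ in $\mathcal V$. It is real, hence symmetric. The upper bound on $\kappa$ follows from (14).

For the lower bound, apply Lemma 5 to $p_0p_y$, with $y=\mathbf e_i$. We obtain real $f',f''\in\mathcal C$ with

$$p_0^4-p_y^4=A_0f'+A_yf''.$$

Each $A_z$ changes the parity in $p_z$ and in no other momentum. Applying $\Pi_0$, we may therefore assume that $f'$ is odd in $p_0$ only and $f''$ is odd in $p_y$ only. Then $f_i=f'+f''$ lies in $\Pi_1\mathcal C$, and

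$$\Pi_0Af_i=p_0^4-p_{\mathbf e_i}^4.$$

The right side vanishes in $\mathcal H_0$, so $Af_i=\Pi_2Af_i$ there.

Let $|\xi|=1$, $f=\sum_i\xi_if_i$ and $j=\xi\cdot j^1$. Summation by parts in (1) gives

$$\langle f,j\rangle=-\sum_x(\xi\cdot x)\operatorname{Cov}_\mu(\Pi_0Af,e_x)=\operatorname{Cov}_\mu(p_0^4,p_0^2/2)=6T^3.$$

We also have $\langle f,j\rangle=\langle(\lambda+2\gamma+A)f,w_\lambda\rangle$. Apply Cauchy–Schwarz and (8), and let $\lambda\to0$:

$$36T^6\le\Big(2\gamma\|f\|^2+\frac{\|Af\|^2}{4\gamma}\Big)\Sigma^{11}(\xi).$$

Since $f$ does not depend on $\gamma$, this is the lower bound.

In (U), we have $L_0j^2=-2\gamma j^2$, $\|j^2\|^2=T$ and $\langle j^1,j^2\rangle=T\mu(V')=0$. These give the stated diagonal form. ∎

## 8. The limit at a fixed macroscopic wave number

Fix $\xi$ and write $K=K(\xi)$. For $v\in\mathbb C^\nu$, put

$$u_\varepsilon(v)=(1-\varepsilon^{-2}L)^{-1}\big(((1+K)v)\cdot\eta\big)\in\mathcal A,\qquad I_0v=i\sum_\alpha v_\alpha\,\xi\cdot j^\alpha .$$

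**Proposition 8.** *For every $G\in\mathcal C$, as $\varepsilon\to0$,*
$$\|u_\varepsilon(v)-v\cdot\eta\|_{\varepsilon\xi}\to0,\qquad\mathcal D_{\varepsilon\xi}\big(\varepsilon^{-1}u_\varepsilon(v)-G\big)\to\mathcal D_0\big(w[I_0v]-G\big).$$

*Proof.* Transport everything to $\mathcal H_0$, and put $E_\varepsilon v=J_\varepsilon^{-1}(v\cdot\eta)$. This vector lies in the range of $\Pi_0$. It tends to $E_0v$ by Lemma 3. By (1) and (9),

$$L(\varepsilon)E_\varepsilon v=\varepsilon I_\varepsilon v,\qquad L(\varepsilon)^*E_\varepsilon v=-\varepsilon I_\varepsilon v,$$

where $I_\varepsilon v$ is odd and tends to $I_0v$.

*The corrected observable.* Define

$$\psi_\varepsilon=(\varepsilon^2-L_0)^{-1}I_0v,\qquad f_\varepsilon=E_\varepsilon v+\varepsilon\psi_\varepsilon.$$

Lemma 7 gives $\varepsilon\|\psi_\varepsilon\|\to0$. By Proposition 4,

$$\varepsilon^{-2}L(\varepsilon)f_\varepsilon=B_\varepsilon\psi_\varepsilon^o+\varepsilon\psi_\varepsilon+\rho_\varepsilon,\qquad\rho_\varepsilon=\varepsilon^{-1}(I_\varepsilon v-I_0v)+B_\varepsilon\psi_\varepsilon^e.\tag{15}$$

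The sum of the first two terms converges to $g=B\,w[I_0v]^o$. The remainder $\rho_\varepsilon$ is odd, and $\varepsilon\|\rho_\varepsilon\|\to0$.

*The effective generator.* Pair (15) with the even vector $E_\varepsilon v'$. The remainder drops out, and

$$\langle E_0v',g\rangle=-\lim_{\varepsilon\to0}\langle I_\varepsilon v',\psi_\varepsilon^o\rangle=-\overline{v'}\cdot\Sigma(\xi)v.$$

Since $\chi K=\Sigma$, Proposition 6 shows that $g'=g+E_0Kv$ is orthogonal to $\ker L_0$.

*The error.* Put $z_\varepsilon=J_\varepsilon^{-1}u_\varepsilon(v)-f_\varepsilon$. Then

$$(1-\varepsilon^{-2}L(\varepsilon))z_\varepsilon=g'+\rho_\varepsilon+o(1).\tag{16}$$

Pairing with $z_\varepsilon$ gives

$$\|z_\varepsilon\|^2+\varepsilon^{-2}\mathcal D_0(z_\varepsilon)\le|\langle z_\varepsilon,g'\rangle|+o(1)\big(\|z_\varepsilon\|+\varepsilon^{-1}\|z_\varepsilon^o\|\big).\tag{17}$$

By (8), the left side is bounded. Equation (16) then shows that

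$$L_0z_\varepsilon=L(\varepsilon)z_\varepsilon-\varepsilon B_\varepsilon z_\varepsilon\to0.$$

The graph of $L_0$ is weakly closed, so every weak limit point of $z_\varepsilon$ lies in $\ker L_0$. Hence $\langle z_\varepsilon,g'\rangle\to0$, and the left side of (17) tends to zero.

This proves the first assertion. It also shows that $\varepsilon^{-1}J_\varepsilon^{-1}u_\varepsilon(v)\to w[I_0v]$ in $\mathcal V$, since $\mathcal D_0(E_\varepsilon v)=0$. Finally, $J_\varepsilon^{-1}G\to G$ in $\mathcal V$, because $G$ has finitely many nonzero components $\Pi_lG$. This proves the second assertion. ∎

**Proof of (b).** By Proposition 8, in $\mathcal H_{\varepsilon\xi}$,

$$\varepsilon^{-2}Lu_\varepsilon(v)=u_\varepsilon(v)-((1+K)v)\cdot\eta=-u_\varepsilon(Kv)+o(1)|v|.$$

Differentiate $s\mapsto P_{(t-s)/\varepsilon^2}\,u_\varepsilon(e^{-sK}v)$ and use contractivity. This gives, locally uniformly in $t$,

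$$\big\|P_{t/\varepsilon^2}(v\cdot\eta)-(e^{-tK}v)\cdot\eta\big\|_{\varepsilon\xi}\to0.$$

Pairing with $\eta^\alpha$ proves (b). The spatial sum in (b) converges absolutely by (2) and Lemma 2(i). ∎

## 9. The fluctuation field: proof of (c)

For real $u$ with $\mathcal D(u)<\infty$, define the martingale

$$\mathcal M_s(u)=\sum_x\int_0^sD_xu(\omega(s'-))\,\big(dN_x(s')-\gamma\,ds'\big).$$

It satisfies $\mathbb E\,\mathcal M_s(u)^2=2s\,\mathcal D(u)$. For $u$ in the domain of $L$ in $\mathcal H$,

$$\mathcal M_s(u)=u(\omega(s))-u(\omega(0))-\int_0^sLu(\omega(s'))\,ds'.\tag{18}$$

This holds on $\mathcal C$ and extends by the core property. We write $X^\varepsilon(\phi,f)=\varepsilon^{d/2}\sum_x\phi(\varepsilon x)\tau_xf$, and $Y^\varepsilon(\varphi)=\sum_\alpha X^\varepsilon(\varphi_\alpha,\eta^\alpha)$.

**Step 1: tightness.** As in [Li, Lemma 3.2], we use martingales for long times and a direct estimate for short times. By (1),

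$$Y_t^\varepsilon(\varphi)-Y_0^\varepsilon(\varphi)=\varepsilon\int_0^{t/\varepsilon^2}Z(\omega(s))\,ds,\qquad Z=\sum_{\alpha,i}X^\varepsilon(\partial_i^\varepsilon\varphi_\alpha,j_i^\alpha),$$

where $\partial_i^\varepsilon$ is the forward difference quotient.

We can write $Z=\sum_xp_xz_x$, with $z_x$ depending only on the positions. By Minkowski's inequality, $\sum_xz_x^2$ and $\sum_x(D_xZ)^2$ are bounded in $L^2(\mu)$, uniformly in $\varepsilon$. Since the momenta are independent Gaussians, $\mu(Z^4)\le C$.

Also $SZ=-2Z$. Add (18) to the corresponding formula for the time-reversed process, whose generator is $-A+\gamma S$. This gives the forward–backward decomposition of Lyons and Zheng:

$$4\gamma\int_0^sZ(\omega(s'))\,ds'=\mathcal M_s(Z)+\mathcal M_s^*(Z).$$

By the Burkholder–Rosenthal inequality, both martingales have fourth moment at most $C(s^2+s)$. Jensen's inequality bounds the fourth moment of the integral by $Cs^4$. The smaller of these bounds is at most $Cs^2$. By stationarity,

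$$\mathbb E|Y_t^\varepsilon(\varphi)-Y_{t'}^\varepsilon(\varphi)|^4\le C_\varphi|t-t'|^2.$$

Kolmogorov's criterion and Mitoma's theorem [M] give tightness on every bounded time interval. Let $Y$ be a subsequential limit on $[0,\infty)$. It is stationary, and $\mathbb E\,Y_t(\varphi)^2\le C\|\varphi\|_{L^2}^2$.

**Step 2: martingale approximation.** Take real $\varphi$ with $\hat\varphi\in C_c^\infty$. Let $\mathcal K$ be the differential operator with symbol $K(\xi)$, and put

$$u^\varepsilon=(1-\varepsilon^{-2}L)^{-1}Y^\varepsilon((1+\mathcal K)\varphi).$$

Given $\delta>0$, choose real $G_i^\alpha\in\mathcal C_b$ with $\mathcal D_0(w[j_i^\alpha]-G_i^\alpha)\le\delta^2$. This is possible by Lemma 7, the core property and cutoff. Put

$$G^\varepsilon=\sum_{\alpha,i}X^\varepsilon(\partial_i\varphi_\alpha,G_i^\alpha).$$

For finitely many $f_l\in\mathcal A$ and $\hat\phi_l\in C_c^\infty$, Poisson summation and (5) give, for small $\varepsilon$,

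$$\Big\|\sum_lX^\varepsilon(\phi_l,f_l)\Big\|^2=\int\Big\|\sum_l\hat\phi_l(\xi)f_l\Big\|^2_{\varepsilon\xi}\frac{d\xi}{(2\pi)^d}.$$

The same identity holds for the Dirichlet forms.

Apply Proposition 8 with $v=\hat\varphi(\xi)$. Dominated convergence is justified by the bound

$$\|u_\varepsilon(v)\|_k^2+\varepsilon^{-2}\mathcal D_k(u_\varepsilon(v))\le C|(1+K)v|^2,$$

which follows from (9). We obtain

$$\|u^\varepsilon-Y^\varepsilon(\varphi)\|\to0,\qquad\limsup_{\varepsilon\to0}\mathcal D(\varepsilon^{-1}u^\varepsilon-G^\varepsilon)\le C_\varphi\delta^2.$$

In particular, $\|\varepsilon^{-2}Lu^\varepsilon+Y^\varepsilon(\mathcal K\varphi)\|\to0$. Define

$$\mathcal N_t^\varepsilon(\varphi)=Y_t^\varepsilon(\varphi)-Y_0^\varepsilon(\varphi)+\int_0^tY_s^\varepsilon(\mathcal K\varphi)\,ds.$$

Equation (18) and stationarity now give

$$\limsup_{\varepsilon\to0}\mathbb E\big|\mathcal N_t^\varepsilon(\varphi)-\varepsilon\mathcal M_{t/\varepsilon^2}(G^\varepsilon)\big|^2\le C_\varphi t\delta^2.\tag{19}$$

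**Step 3: the noise is Gaussian.** The martingale in (19) has jumps of size $O(\varepsilon^{1+d/2})$. Its predictable quadratic variation is

$$\int_0^t\Gamma^\varepsilon(\omega(s/\varepsilon^2))\,ds,\qquad\Gamma^\varepsilon=\gamma\sum_x(D_xG^\varepsilon)^2.$$

By (2), $\operatorname{Var}_\mu\Gamma^\varepsilon=O(\varepsilon^d)$. The mean of $\Gamma^\varepsilon$ is $2\mathcal D(G^\varepsilon)$. As $\varepsilon\to0$ and then $\delta\to0$, this mean tends to $2\mathfrak s(\varphi,\varphi)$, where

$$\mathfrak s(\varphi,\psi)=\int\overline{\hat\varphi(\xi)}\cdot\Sigma(\xi)\hat\psi(\xi)\,\frac{d\xi}{(2\pi)^d}.$$

Martingales with uniformly vanishing jumps, whose predictable covariations converge to deterministic linear functions of time, converge to Brownian motion [EK, Theorem 7.1.4]. By polarization, this applies jointly to finitely many test functions. With (19), it shows that

$$\mathcal N_t(\varphi)=Y_t(\varphi)-Y_0(\varphi)+\int_0^tY_s(\mathcal K\varphi)\,ds$$

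is a centred Gaussian family with covariance $2(t\wedge t')\,\mathfrak s(\varphi,\psi)$. By continuity, this extends to all Schwartz test functions.

**Step 4: identification.** Variation of constants gives

$$Y_t(\varphi)=Y_0(e^{-t\mathcal K}\varphi)+\mathcal N_t(\varphi)-\int_0^t\mathcal N_s\big(\mathcal Ke^{-(t-s)\mathcal K}\varphi\big)\,ds.$$

The last two terms form the Wiener integral $\int_0^td\mathcal N_s(e^{-(t-s)\mathcal K}\varphi)$. By (a), $e^{-t\mathcal K}\varphi\to0$ in $L^2$ as $t\to\infty$. So the first term tends to zero in mean square.

Shift any finite collection of times to infinity. By stationarity, the finite-dimensional laws of $Y$ are the limits of the laws of these Wiener integrals. They are therefore centred Gaussian. Since $\chi K=K^{\mathsf T}\chi=\Sigma$, for $\xi\ne0$ we have

$$2\int_0^\infty e^{-sK^{\mathsf T}}\,\Sigma\,e^{-(s+t)K}\,ds=\chi e^{-tK}.$$

This is the covariance stated in (c). All subsequential limits thus have the same law, and the theorem is proved. ∎
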